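# Boundary Estimation on Manifolds from Noisy Data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Locating the boundary of a data manifold is a basic step in correcting density estimates and in solving boundary value problems on point clouds. Optimal rates for this task have been available only when the noise is negligible. We remove this restriction. For a $C^\beta$ manifold with boundary, a $C^s$ sampling density and additive Gaussian noise of size $\sigma$, we determine the minimax Hausdorff risk of estimating the boundary, and of estimating the manifold. The bounds match up to constants, jointly in $\sigma$ and the sample size $n$. Following an idea of Berry and Sauer, the estimator compares kernel-weighted moments against a virtual boundary. We use polynomial kernels, from which the noise can be removed without bias. For fixed noise the rate is $(\log\log n/\log n)^{\min\{\beta,\,2+2s\}}$, so each derivative of the density is worth two derivatives of the boundary.

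## 1. Introduction

High-dimensional data are often modeled as lying near a low-dimensional manifold. Under this assumption, statistical rates depend on the dimension of the manifold and not on that of the ambient space. Manifolds that arise from measurements usually have a boundary, since the parameters generating the data have a limited range. One needs the location of this boundary to correct a kernel density estimate or to impose boundary conditions on a graph Laplacian, and it is rarely known in advance.

For exact samples, the boundary can be located by kernel averages [3, 7], and Aamari, Aaron and Levrard [1] found the optimal rate for $C^2$ manifolds up to a logarithm. They left the case of noisy samples open. Noise changes the problem, because the outermost observations are then those with the largest errors. Moreover, after blurring, a small displacement of the boundary looks like a small change in the unknown density nearby.

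Here we solve this problem for Gaussian noise of known size. Theorem 3.1 gives the minimax risk at every noise level, for every boundary smoothness $\beta\ge2$ and every density smoothness $0\le s\le\beta-1$. The upper and lower bounds match, including their logarithmic factors.

The starting point is an observation of Berry and Sauer [3]: in the ratio of the first and zeroth kernel moments the unknown density cancels, and what remains determines the distance to the boundary. We turn this ratio into a test of a proposed *virtual boundary*. Higher moments cancel the derivatives of the density, as extrapolation does in [3]. To remove the noise we take the kernel to be a polynomial. A polynomial of degree $L$ resolves lengths $1/L$ inside an interval, but lengths $1/L^2$ at its endpoints. Since the data lie on one side of the boundary, we can use the finer resolution in the direction across it.

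Section 2 reviews earlier work. Section 3 states the rate, constructs the estimator and gives examples, and Section 4 discusses limitations. The proofs are in Appendices A and B.

## 2. Background

Let $M\subset\mathbb R^D$ be a compact $d$-dimensional manifold with boundary $\partial M$, and let $\mu=f\,dV$ be a probability measure on $M$. We observe
$$Y_i=X_i+\sigma Z_i,\qquad i=1,\dots,n, \tag{1}$$
where the $X_i\sim\mu$ and $Z_i\sim N(0,I_D)$ are all independent. Error is measured in the Hausdorff distance $d_H$.

The noiseless theory began with full-dimensional sets, for which a $C^\beta$ boundary can be estimated at the rate $(\log n/n)^{\beta/(\beta+d-1)}$ [19]. Manifolds without boundary were treated in [2, 13, 18]. For $C^2$ manifolds with boundary, the estimator of [1] attains $(\log n/n)^{2/(d+1)}$.

With noise, endpoints and supports were studied in [15, 16, 22]. For fixed $\sigma$, Genovese et al. [13] estimate a manifold at a rate close to $(\log n)^{-1/2}$. Brunel, Klusowski and Yang [5] obtain $\log\log n/\sqrt{\log n}$ for convex bodies. The best general bound we know of is that of Capitao-Miniconi, Gassiat and Lehéricy [8]. It is $1/\log n$ up to powers of $\log\log n$ for compact supports, and it allows unknown noise under an identifiability condition. Manifold fitting methods [10, 11, 20] handle Gaussian noise for manifolds without boundary. None of these works gives the optimal rate for a smooth boundary, or its dependence on the density.

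The statistics of [3] are the kernel density estimator (KDE) and the boundary direction estimator (BDE). Let $b_x$ be the distance from $x\in M$ to the boundary, and let $\eta_x$ be the outward direction. For a Gaussian kernel $K$ and no noise, to leading order in $h$,
$$\frac1{h^d}\int K\Big(\frac{z-x}h\Big)d\mu(z)\approx f(x)\,\frac{1+\operatorname{erf}(b_x/h)}2,\qquad \frac1{h^{d}}\int K\Big(\frac{z-x}h\Big)\frac{z-x}{h}\,d\mu(z)\approx-\eta_xf(x)\,\frac{e^{-b_x^2/h^2}}{2\sqrt\pi}. \tag{2}$$
Their ratio determines $b_x$. Berry and Sauer then cut the kernel at a virtual boundary, where its moments are known exactly, and extrapolate to remove the bias caused by $\nabla f$.

## 3. Boundary Estimation

Fix $2\le d\le D$, $\beta\ge2$ and $0\le s\le\beta-1$. Let $\mathcal P$ be the class of measures $\mu=f\,dV$ for which $M$ is a $C^\beta$ manifold with nonempty boundary and $f$ is a $C^s$ density bounded below. All bounds are controlled by one constant $A$, as specified in Definition A.1. The case $s=0$ means that $f$ is only bounded above and below. We normalize so that $M\subset B(0,1/8)$ and $\sigma\le1$.

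Set
$$\gamma=2+\frac{d-1}\beta,\qquad \Lambda=\frac n{\log n}\,\sigma^{(1+s)\gamma-1},\qquad \ell=\log(e+\Lambda).$$
The resolutions available along and across the boundary will be
$$h_*=\frac{\log(1+\sigma\sqrt\ell)}{\ell},\qquad \lambda_*=\left(\frac{\log\big(1+(\sigma\sqrt\ell)^{1/2}\big)}{\ell}\right)^2 .$$

**Theorem 3.1 (Minimax Rate).** *Let $A\ge A_0(d,D,\beta,s)$, and define*
$$\delta_n=\Big(\frac{\log n}n\Big)^{\frac\beta{\beta+d-1}}+\Big(\frac{\sigma\log n}n\Big)^{\frac\beta{2\beta+d-1}}+\lambda_*^{1+s}+h_*^\beta. \tag{3}$$
*There are $c,C>0$, depending only on $(d,D,\beta,s,A)$, such that for all $n\ge3$ and $0<\sigma\le1$,*
$$c\,\delta_n\le\inf_{\hat S}\sup_{\mu\in\mathcal P}\mathbb E\,d_H(\hat S,\partial M)\le C\delta_n,$$
*where the infimum is over all set-valued estimators. The same bounds hold with $M$ in place of $\partial M$.*

As the noise increases, (3) passes through four regimes.

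| Noise level | Order of the risk |
|---|---|
| $\sigma\le(\log n/n)^{\beta/(\beta+d-1)}$ | $(\log n/n)^{\beta/(\beta+d-1)}$ |
| larger $\sigma$, with $\Lambda\le1$ | $(\sigma\log n/n)^{\beta/(2\beta+d-1)}$ |
| $\Lambda\ge1$ and $\sigma^2\ell\le1$ | $(\sigma\ell^{-3/2})^{1+s}+(\sigma\ell^{-1/2})^\beta$ |
| $\sigma^2\ell\ge1$ | $\big(\log(1+\sigma^2\log n)/\log n\big)^{\min\{\beta,\,2+2s\}}$ |

The first row has the familiar noiseless form. The contribution of this paper lies in the other three.

The estimator is built in three steps. Section 3.1 introduces moments that detect a displaced boundary. Section 3.2 estimates these moments from noisy data. Section 3.3 selects a manifold that agrees with all of them.

### 3.1. Distance to a Virtual Boundary

Fix an odd integer $p$ with $2p\ge\beta+1$, and let $q=\lceil d+\beta\rceil+1$. For $0<h\le1$, let $L$ be the least odd integer with $L\ge1/h$, and define
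$$k_h(y)=1-\left(1-\Big(\frac{\sin(L\arcsin y)}{Ly}\Big)^2\right)^p,\qquad K_h(z)=\prod_ik_h(z_i)^q .$$
The function $k_h$ is an even polynomial of degree $O(1/h)$ with a flat peak of width $h$. We use $K_h$ in both $\mathbb R^{d-1}$ and $\mathbb R^D$.

Across the boundary we use $J_\lambda(t)=k_{\sqrt\lambda}(\sqrt t)^{4q}$. This polynomial has width $\lambda$ on $t\ge0$, although its degree is only $O(\lambda^{-1/2})$. Let $\tau$ be the constant of Lemma A.2. For $\lambda\le\tau$, let $Q$ be the polynomial of degree $\lfloor s\rfloor+1$ with $Q(0)=1$ for which $\psi_\lambda=J_\lambda Q$ satisfies
$$\int_0^\tau t^j\psi_\lambda(t)\,dt=0,\qquad 0\le j\le\lfloor s\rfloor. \tag{4}$$
Thus $Q$ is an orthogonal polynomial for the weight $J_\lambda$. Moment conditions of this kind are classical for boundary kernels [12].

The kernel $\psi_\lambda$ grows rapidly for $t<0$, so we must suppress distant parts of the manifold that cross the virtual boundary. Put $\beta'=\beta$ if $\beta>2$, and $\beta'=3$ if $\beta=2$. We use the window
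$$\chi_\lambda(z)=\prod_r\prod_{i=1}^Dk_r(z_i)^{m_r},\qquad m_r=\big\lceil C_\chi\, r^{\beta'/2}/\sqrt\lambda\,\big\rceil,$$
where $r$ runs over the powers of two in $[\lambda^{1/\beta'},1]$ and $C_\chi$ is a large constant. This is a fast decreasing polynomial in the sense of Ivanov and Totik [17].

A virtual boundary is specified by a point $x$, an affine map $u:\mathbb R^D\to\mathbb R^{d-1}$ giving coordinates along it, and a polynomial $t$ of degree at most $\beta$ measuring depth behind it. The corresponding test function is
$$\phi(z)=K_h(u(z))\,\psi_\lambda(t(z))\,\chi_\lambda(z-x). \tag{5}$$
When $s<1$, we have $\psi_\lambda(t)=J_\lambda(t)(1-t/\bar t)$, where $\bar t$ is the mean depth under $J_\lambda$ on $[0,\tau]$. The equation $\int\phi\,d\mu=0$ then says that the ratio of the BDE to the KDE has the value predicted by the virtual boundary. This is the estimating equation behind (2).

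To detect displacement normal to the manifold, we also use a polynomial version of the BDE itself:
$$\phi(z)=h^{-1}K_h(z-y)\,\rho(z),\qquad \deg\rho\le\beta. \tag{6}$$

**Theorem 3.2 (Detecting a Displacement).** *There are $\epsilon,\Delta_0,c>0$ with the following property. Let $\mu,\tilde\mu\in\mathcal P$ have supports at Hausdorff distance $\Delta\in(0,\Delta_0]$, and suppose*
$$h^\beta\le\epsilon\Delta\le(2h)^\beta,\qquad h^\beta\le\lambda\le h^{\beta/(1+s)}. \tag{7}$$
*Then some $\phi$ of the form (5) or (6) satisfies*
$$\Big|\int\phi\,d\tilde\mu-\int\phi\,d\mu\Big|\ge c\,\Delta h^{d-1}.$$

The proof is in Appendix A. Intuitively, (4) makes the statistic blind to the density up to an error $\lambda^{1+s}$ per unit of boundary area. Any mass beyond the virtual boundary is counted with weight at least one.

### 3.2. Noise Correction

Let $Z'$ be an independent copy of $Z\sim N(0,I_D)$, and put $W=Z+iZ'$. For a real polynomial $\phi$, define the real polynomial
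$$\phi^*(y)=\mathbb E\,\phi(y+i\sigma Z').$$
The coordinates of $W$ are independent and rotation invariant in $\mathbb C$, so every nonconstant monomial in $W$ has mean zero. Together with Jensen's inequality, this gives
$$\mathbb E\,\phi^*(Y)=\int\phi\,d\mu,\qquad \mathbb E\,\phi^*(Y)^2\le\int\mathbb E|\phi(z+\sigma W)|^2\,d\mu(z). \tag{8}$$
This use of imaginary noise is due to Stefanski [23]. It removes all bias, at a cost in variance that depends on the growth of $\phi$ at complex arguments.

**Theorem 3.3 (Variance).** *There are $C_1,C\geq1$ such that, if also $h\ge C_1h_*$ and $\lambda\ge C_1\lambda_*$, the function $\phi$ of Theorem 3.2 satisfies*
$$\operatorname{var}\phi^*(Y)\le C(\lambda+\sigma)\,h^{d-1}e^{\ell/2}$$
*under both $\mu$ and $\tilde\mu$.*

The proof is in Appendix A. Intuitively, the sample can afford complex excursions of size $\sigma\sqrt\ell$. The kernel along the boundary reacts to the size of such an excursion, and the kernel across it reacts to its square root. This is the difference between $h_*$ and $\lambda_*$.

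### 3.3. The Estimator

Let $\mathcal F$ consist of the functions (5) and (6) in which $h\in[1/n,1]$ is a power of two, $\lambda=\max\{h^\beta,C_1\lambda_*\}$, and $x,y,u,t,\rho$ have rational coefficients. We include (5) only when $\lambda\le\tau$.

Divide the sample into $B=\lceil C_2\log n\rceil$ blocks of size $n'=\lfloor n/B\rfloor$, where $C_2$ is a large constant. For $\phi\in\mathcal F$ and rational $b$, let $E_{\phi,b}$ be the event that the average of $\phi^*$ over a block exceeds $b$. Write $\hat P(E)$ for the fraction of blocks in which $E$ occurs, and $P_\mu(E)$ for its probability under $\mu$. Choose $\hat\mu\in\mathcal P$ with
$$\sup_{\phi,b}\big|\hat P(E_{\phi,b})-P_{\hat\mu}(E_{\phi,b})\big|\le\tfrac18, \tag{9}$$
and output its support $\hat M$ and the boundary $\partial\hat M$. If no such measure exists, output a fixed member of the class. This rule combines Yatracos's minimum distance method [25] with the blocks used in median-of-means estimation [21].

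Appendix A shows that it attains (3), and Appendix B shows that no estimator does better.

**Example 3.4 (Fixed Noise).** Let $\sigma$ be fixed and $\beta=6$. The risk has order $(\log\log n/\log n)^\kappa$, where $\kappa=2$ for bounded densities, $\kappa=4$ for Lipschitz densities, and $\kappa=6$ for $s\ge2$. Smoothness of the boundary beyond $2+2s$ is of no use.

**Example 3.5 (A Surface with Small Noise).** Let $d=\beta=2$ and $\sigma=n^{-1/2}$. For bounded densities the risk has order $n^{-1/2}(\log n)^{-3/2}$, only a logarithmic gain over the noise level. For Lipschitz densities it has order $n^{-3/5}(\log n)^{2/5}$. In the absence of noise the two classes have the same rate.

**Example 3.6 (Uniform Sampling).** For $s=\beta-1$ we have $\lambda_*^{1+s}\le Ch_*^\beta$, and the lower bounds for the other three terms of (3) use constant densities only. Knowing that the sample is exactly uniform therefore gives the same rate as knowing that $f\in C^{\beta-1}$.

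## 4. Discussion

Comparing kernel moments against a virtual boundary, which was introduced in [3] as a step in density estimation, leads to an optimal boundary estimator at every noise level. Under noise, the regularity of the density becomes part of the geometric problem. The lower bound explains why: a thin layer added outside the boundary can be imitated, in many moments at once, by a change of density inside it.

The result has several limitations. The noise is isotropic and Gaussian, and $\sigma$ and the class parameters are known. The constants depend on $D$. The rule (9) searches over the model class, so we make no claim of computational efficiency. Adaptation to $\sigma$, $\beta$ and $s$, and an efficient algorithm with the same risk, remain open.

## Appendix A. Proofs for the Upper Bound

We begin with the assumptions on the manifold. For $\alpha>0$, the $C^\alpha$ norm bounds the derivatives of order at most $k=\lceil\alpha\rceil-1$ and the $(\alpha-k)$-Hölder constants of those of order $k$. The $C^0$ norm is the supremum norm of a measurable function. Constants $c,C$ depend only on $(d,D,\beta,s,A)$ and may change from line to line. We write $t_\pm=\max\{\pm t,0\}$ and $\mathbb H=\mathbb R^{d-1}\times[0,\infty)\times\{0\}^{D-d}$.

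**Definition A.1.** A probability measure $\mu=f\,dV$ belongs to $\mathcal P$ if the following hold.

- Its support is a compact manifold $M\subset B(0,1/8)$ with $\partial M\ne\emptyset$.
- For each $y\in M$ there is $\Phi:B(y,1/A)\to\mathbb R^D$ with $\|\Phi\|_{C^\beta}\le A$, $|\Phi(z)-\Phi(z')|\ge|z-z'|/A$ and $M\cap B(y,1/A)=\Phi^{-1}(\mathbb H)$.
- The density satisfies $f\ge1/A$ on $M$, and it extends to $\mathbb R^D$ with $C^s$ norm at most $A$.

We use three standard consequences of these charts.

- We have $\mu(B(z,r))\le Cr^d$ for all $z$ and $r$, and $\mu(B(y,r))\ge cr^d$ for $y\in M$ and $r\le1$.
- In a ball of fixed radius about any of its points, $M$ lies in a $C^\beta$ graph over its tangent space. The same holds for $\partial M$.
- For $x\in\partial M$, let $H_x=\{e\in T_xM:\langle e,\eta_x\rangle\le0\}$. Inside $B(x,r)$, each of $M$ and $x+H_x$ is within $Cr^2$ of the other.

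**Lemma A.2.** *Let $\mu,\tilde\mu\in\mathcal P$ have supports $M,\tilde M$, and let $\Delta=d_H(M,\tilde M)$.*

*(i) We have $d_H(\partial M,\partial\tilde M)\le C\Delta$.*

*(ii) There is a constant $\tau\in(0,1/4]$ such that the following holds for $\Delta\le c$ and $x\in\partial M$. Let $u(z)\in\mathbb R^{d-1}$ be the projection of $z-x$ on $T_x\partial M$. There are a set $U\supset B(x,c)$ and a polynomial $t$ of degree at most $\beta$, with bounded coefficients and with $t(z)=-\langle z-x,\eta_x\rangle$ when $u(z)=0$, such that $(u,t)$ maps $M\cap U$ bijectively onto*
$$\{|u|<\tau,\ G(u)\le t<\tau\}.$$
*In these coordinates $\mu$ has a density $F\ge c$, which extends to $\{|u|<\tau,|t|<\tau\}$ with bounded $C^s$ norm. The same holds for $\tilde\mu$, with functions $\tilde G,\tilde F$. Both $G$ and $\tilde G$ have bounded $C^\beta$ norm, and*
$$-C|u|^{\beta'}\le G(u)\le C|u|^\beta,\qquad |G-\tilde G|\le C\Delta,\qquad |z-x|\le C(|u|+|t|+\Delta)\ \text{ on }(M\cup\tilde M)\cap U. \tag{A.1}$$

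*Proof.* (i) We may assume that $\Delta$ is small. Take $x\in\partial M$ and $y\in\tilde M$ with $|x-y|\le\Delta$. The space $(T_x\partial M)^\perp$ has dimension $D-d+1$, so it contains a unit vector $e\in T_y\tilde M$. Choose its sign so that $\langle e,\eta_x\rangle\ge0$. Then $e$ is at distance one from $H_x$.

If $y$ were farther than a large multiple of $\Delta$ from $\partial\tilde M$, then $\tilde M$ would contain a point $y+4\Delta e+O(\Delta^2)$. Its distance from $M$ would be at least $3\Delta-O(\Delta^2)>\Delta$, a contradiction. Exchanging $M$ and $\tilde M$ finishes the proof of (i).

(ii) On $\partial M$ near $x$, write $-\langle z-x,\eta_x\rangle=g(u)$, where $g\in C^\beta$ vanishes to first order at $0$. Set $t=-\langle z-x,\eta_x\rangle-P(u)$. For $\beta>2$, let $P$ be the Taylor polynomial of $g$ of degree less than $\beta$. For $\beta=2$, let $P=-C|u|^2$ with $C$ so large that $P\le g$. Then $G=g-P$ satisfies the first bound in (A.1).

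By (i), there is $\tilde x\in\partial\tilde M$ within $C\Delta$ of $x$. Comparing the two manifolds at radius $\sqrt\Delta$ shows that their tangent half-planes at $x$ and $\tilde x$ differ by $O(\sqrt\Delta)$. Hence, on a ball $B(x,r_0)$ of small fixed radius, $(u,t)$ is a $C^\beta$ coordinate system on the graphs containing $M$ and $\tilde M$. Both boundaries are nearly horizontal in these coordinates, and both manifolds lie on the side of increasing $t$.

Take $U=B(x,r_0)\cap\{|u|<\tau,|t|<\tau\}$ with $\tau$ small relative to $r_0$. The inverse function theorem gives the stated descriptions and the last bound in (A.1). The Jacobians are $C^{\beta-1}$ and $s\le\beta-1$, so $F,\tilde F\in C^s$. The bound on $G-\tilde G$ follows from (i). ∎

**Lemma A.3.** *Let $r=\Delta^{1/\beta}$. Let $E\subset B(v_0,r)$ be a convex set containing $v_0$ and a ball of radius $cr$. If $\|g\|_{C^\beta(E)}\le C$ and $|g|\le C\Delta$ on $E$, then $|g(v)-g(v_0)|\le C\Delta|v-v_0|/r$ on $E$.*

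*Proof.* The Taylor polynomial of $g$ at $v_0$ differs from $g$ by at most $C|v-v_0|^\beta\le C\Delta|v-v_0|/r$. It is therefore bounded by $C\Delta$ on a ball of radius $cr$. Rescaling, and using the equivalence of norms on polynomials of bounded degree, shows that its gradient is at most $C\Delta/r$ on $B(v_0,r)$. ∎

**Lemma A.4.** *Let $z$ and $t$ be real with $|z|,|t|\le1/4$, and let $\zeta$ be complex.*

*(i) We have $K_h(z)\ge0$, $K_h(z)\ge c$ for $|z|\le ch$, and*
$$|K_h(z+\zeta)|\le C(1+|\zeta|)^{C/h}(1+|z|/h)^{-q}.$$

*(ii) We have $\psi_\lambda\ge1$ on $(-\infty,0]$, and*
$$|\psi_\lambda(t+\zeta)|\le Ce^{C\sqrt{t_-/\lambda}}\,(1+\sqrt{|\zeta|})^{C/\sqrt\lambda}\,(1+t_+/\lambda)^{-q}.$$

*(iii) Given $C_0$, one can choose $C_\chi$ so that $0\le\chi_\lambda(z)\le1$, $1-\chi_\lambda(z)\le C|z|^\beta/\lambda$, and*
$$|\chi_\lambda(z+\zeta)|\le C(1+|\zeta|)^{C/\sqrt\lambda}\exp\big(-C_0|z|^{\beta'/2}/\sqrt\lambda\big).$$
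*The constants in (iii) may depend on $C_0$.*

*Proof.* Let $S(y)=\sin(L\arcsin y)/(Ly)$. On $[-1,1]$ we have $|S|\le\min\{1,h/|y|\}$ and $1-S^2\le Cy^2/h^2$. On the imaginary axis $S\ge1$. Since $p$ is odd, $k_h\ge1$ on the imaginary axis. On $[-1,1]$,
$$0\le k_h(y)\le\min\{1,\sqrt p\,h/|y|\},\qquad 1-k_h(y)\le C(|y|/h)^{2p}. \tag{A.2}$$

By Bernstein's lemma [4], a polynomial of degree $N$ bounded by one on $[-1,1]$ is bounded by $\max|v\pm\sqrt{v^2-1}|^N$ at $v\in\mathbb C$. For $v=y+\zeta$ with $|y|\le1/2$, this is at most $(1+6|\zeta|)^N$. Apply this to $k_h(v)$ and to $vk_h(v)/(\sqrt p\,h)$, and use $1+|\zeta|/h\le(1+|\zeta|)^{1/h}$. We obtain
$$|k_h(y+\zeta)|\le(1+|\zeta|)^{C/h}\min\{1,\sqrt p\,h/|y|\},\qquad |y|\le\tfrac12. \tag{A.3}$$
This proves (i).

For (ii), the roots $t_j$ of the orthogonal polynomial $Q$ are positive. Thus $Q\ge1$ and $J_\lambda\ge1$ on $(-\infty,0]$. With $P=Q/(t-t_j)$, orthogonality gives
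$$t_j=\frac{\int_0^\tau tP^2J_\lambda}{\int_0^\tau P^2J_\lambda}\ge c\lambda,$$
because $J_\lambda\ge c$ on $[0,c\lambda]$ and $J_\lambda\le C(1+t/\lambda)^{-2q}$ on $[0,\tau]$. Hence $|Q(v)|\le C(1+|v|/\lambda)^q$ for complex $v$.

One of the square roots of $t+\zeta$ lies within $a=\sqrt{t_-+|\zeta|}$ of $\sqrt{t_+}$. So (A.3) gives
$$|J_\lambda(t+\zeta)|\le C(1+a)^{C/\sqrt\lambda}(1+t_+/\lambda)^{-2q}.$$
Also $1+|t+\zeta|/\lambda\le(1+t_+/\lambda)(1+a)^{2/\sqrt\lambda}$ and $1+a\le e^{\sqrt{t_-}}(1+\sqrt{|\zeta|})$. Combining these bounds proves (ii).

For (iii), we have $\sum_rm_r/r\le C/\sqrt\lambda$, because $\beta'>2$. With (A.3), this gives the factor involving $\zeta$. Let $r$ be the largest power of two with $e\sqrt p\,r\le\max_i|z_i|$. If $r\ge\lambda^{1/\beta'}$, one of the factors contributes $e^{-m_r}$, which gives the required decay for large $C_\chi$. Otherwise $|z|^{\beta'/2}/\sqrt\lambda$ is bounded.

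Finally, (A.2) gives
$$1-\chi_\lambda(z)\le C\sum_rm_r(|z|/r)^{2p}\le C(|z|/\lambda^{1/\beta'})^{2p}.$$
Since $1-\chi_\lambda\le1$ and $2p\ge\beta'$, this is at most $C|z|^{\beta'}/\lambda\le C|z|^\beta/\lambda$. ∎

*Proof of Theorem 3.2.* We choose $\epsilon$ first and then $\Delta_0$. The constants $c,C$ in this proof do not depend on $\epsilon$. By (7), $\lambda\le h$, and $\Delta/h$ can be made as small as we wish by decreasing $\Delta_0$.

After exchanging the measures if necessary, there is $y\in\tilde M$ at distance $\Delta$ from $M$. Let $x\in M$ be a nearest point. Then
$$y-x=\Delta(\xi\eta_x+\nu),\qquad \xi\ge0,\quad \nu\perp T_xM,\quad \xi^2+|\nu|^2=1,$$
with $\xi=0$ if $x$ is an interior point.

*Case 1: $\xi\ge1/2$.* Take $\phi$ as in (5), with $u,t$ from Lemma A.2, and put
$$\Gamma(\zeta)=(1+|\zeta|)^{1/h}(1+\sqrt{|\zeta|})^{1/\sqrt\lambda}.$$
Since $t$ has bounded degree and coefficients, $1+\sqrt{|t(z+\zeta)-t(z)|}\le(1+\sqrt{|\zeta|})^C$. By (A.1), $t_-\le C|z-x|^{\beta'}$ on $M\cap U$, and $t_-\le C(\Delta+|z-x|^{\beta'})$ on $\tilde M\cap U$. Outside $U$ we have $|z-x|\ge c$, and Lemma A.4(ii), applied at $0$, bounds $|\psi_\lambda(t(z+\zeta))|$ by $Ce^{C/\sqrt\lambda}\Gamma(\zeta)^C$.

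Choose $C_0$ so large that the window absorbs the growth of $\psi_\lambda$ in both regions. For $z\in M\cup\tilde M$ we then have
$$|\phi(z+\zeta)|\le C\,\Gamma(\zeta)^C\times\begin{cases}e^{C\sqrt{\Delta/\lambda}}\,(1+|u|/h)^{-q}(1+t_+/\lambda)^{-q},&z\in U,\\ e^{-1/\sqrt\lambda},&z\notin U.\end{cases} \tag{A.4}$$
On $M$, the factor $e^{C\sqrt{\Delta/\lambda}}$ can be omitted. The complement of $U$ contributes at most $C\lambda^{d+\beta}\le Ch^{d-1+\beta}$ to either integral of $\phi$.

Inside $U$, fix $u$ and decompose the integral over $t$:
$$\int_G^\tau\psi_\lambda\chi_\lambda F=\int_0^\tau\psi_\lambda F-\int_0^{G_+}\psi_\lambda F-\int_{G_+}^\tau\psi_\lambda(1-\chi_\lambda)F+\int_{-G_-}^0\psi_\lambda\chi_\lambda F. \tag{A.5}$$
By (4) and Taylor's theorem, the first term is $O(\lambda^{1+s})=O(h^\beta)$. The second is $O(G_+)$. By Lemma A.4 and (A.1), the third is $O(|u|^\beta+\lambda^\beta+\Delta^\beta)=O(|u|^\beta+h^\beta)$. The fourth is nonnegative. The same statements hold for $\tilde G,\tilde F$.

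For $\mu$, we have $|G|\le C|u|^\beta$ and $|\psi_\lambda\chi_\lambda|\le C$ on $M\cap U$. Integrating (A.5) against $K_h(u)$ therefore gives
$$\Big|\int\phi\,d\mu\Big|\le Ch^{d-1+\beta}.$$

For $\tilde\mu$, the point $y$ has $u=0$ and $t=-\xi\Delta$, so $\tilde G(0)\le-\Delta/2$. Since $|\tilde G|\le C(\Delta+|u|^\beta)$, Lemma A.3 gives $\tilde G\le-\Delta/4$ for $|u|\le c\Delta^{1/\beta}$. In particular, $\tilde G_+\le C|u|^\beta$ for all $|u|<\tau$.

For $|u|\le ch$ and $-\Delta/4\le t\le0$, we have $1-\chi_\lambda\le C(c+\Delta/h)^\beta\le1/2$, provided $c$ and $\Delta_0$ are small. Since $\psi_\lambda\ge1$ there, the fourth term of (A.5) is at least $c\Delta$ for these $u$. Thus
$$\int\phi\,d\tilde\mu\ge c\Delta h^{d-1}-Ch^{d-1+\beta}.$$
As $h^\beta\le\epsilon\Delta$, the claim follows for small $\epsilon$.

*Case 2: $\xi<1/2$.* Now $|\nu|\ge1/2$. Let $\pi$ be the projection on $T_xM$, and let $P$ be the Taylor polynomial, of degree less than $\beta$, of the graph containing $M$ near $x$. Take $\phi$ as in (6), with
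$$\rho(z)=\langle\nu,\ z-x-P(\pi(z-x))\rangle.$$
Then $|\rho|\le C|z-x|^\beta$ on $M$, and hence $|\rho|\le C(\Delta+|z-y|^\beta)$ on $\tilde M$. Also $\rho(y)=|\nu|^2\Delta-O(\Delta^2)\ge\Delta/8$.

Lemma A.3, applied in a chart of $\tilde M$ at $y$, gives $\rho\ge\Delta/16$ on $\tilde M\cap B(y,c\Delta^{1/\beta})$. Consequently $\rho\ge-C|z-y|^\beta$ on all of $\tilde M$. The volume bounds and Lemma A.4(i) now give
$$\Big|\int\phi\,d\mu\Big|\le Ch^{d-1+\beta},\qquad \int\phi\,d\tilde\mu\ge c\Delta h^{d-1}-Ch^{d-1+\beta},$$
and we conclude as before. ∎

*Proof of Theorem 3.3.* The constant $\epsilon$ is now fixed, so $\Delta\le C\lambda$. The inequality $1+ab\le(1+a)^{\max\{1,b\}}$ for $a,b\ge0$ shows that, for every $w\ge0$,
$$\log(1+\sigma w)\le h_*(\ell+w^2),\qquad \log(1+\sqrt{\sigma w})\le\sqrt{\lambda_*}\,(\ell+w^2).$$
Given any constant $C$, a large $C_1$ therefore ensures
$$\Gamma(\sigma W)^{C}\le e^{(\ell+|W|^2)/4}. \tag{A.6}$$
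The variable $e^{|W|^2/4}$ remains integrable after multiplication by any power of $|W|$.

In Case 1, combine (8), (A.4) and (A.6). Since $G_-,\tilde G_-\le C(\Delta+|u|^\beta)$, under either measure
$$\mathbb E\,\phi^*(Y)^2\le Ce^{\ell/4}\Big(\int(1+|u|/h)^{-2q}(\lambda+|u|^\beta)\,du+e^{-2/\sqrt\lambda}\Big)\le C\lambda h^{d-1}e^{\ell/4}.$$

In Case 2, use $|\rho(z+\zeta)|\le|\rho(z)|+C|\zeta|(1+|\zeta|)^\beta$ and Lemma A.4(i). This gives
$$\mathbb E\,\phi^*(Y)^2\le Ch^{d-2}(\Delta+\sigma)^2e^{\ell/4}.$$
Since $\Delta\le h$ and $h\ge h_*\ge\sigma/(2\ell)$, we have $(\Delta+\sigma)/h\le C\ell\le Ce^{\ell/4}$. The claimed bound follows. ∎

*Proof of the upper bound in Theorem 3.1.* We may assume that $n$ is large, since the loss is bounded and $\delta_n\ge1/n$.

We first show that the events $E_{\phi,b}$ are estimated uniformly. For each of the $O(\log n)$ bandwidths, the block average of $\phi^*$ minus $b$ is a polynomial of degree $O(n)$ in a bounded number $k$ of parameters. By Warren's bound [14], $B\ge k$ polynomials of degree $N$ in $k$ variables have at most $(8eNB/k)^k$ sign patterns. Our events therefore have shatter coefficient $\mathcal S\le n^C$ on $B\le n$ blocks.

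The Vapnik–Chervonenkis inequality [9, Theorem 12.5] bounds the probability of a uniform deviation larger than $\varepsilon$ by $8\mathcal Se^{-B\varepsilon^2/32}$. For large $C_2$, with probability at least $1-1/n$,
$$\sup_{\phi,b}|\hat P(E_{\phi,b})-P_\mu(E_{\phi,b})|\le\tfrac1{16}. \tag{A.7}$$
To make $\hat\mu$ measurable, take the first solution of (9) in a countable subfamily of $\mathcal P$ whose block distributions are dense in total variation. On the event (A.7) a solution exists, and $P_{\hat\mu}$ and $P_\mu$ differ by at most $3/16$ on every $E_{\phi,b}$.

It remains to show that any $\mu,\tilde\mu\in\mathcal P$ with $\Delta\ge C_3\delta_n$, for a large constant $C_3$, differ by at least $1/2$ on some $E_{\phi,b}$. By Chebyshev's inequality, it suffices to find $\phi$ for which $n'$ times the squared difference of means exceeds twenty times both variances. Means and variances are continuous in the parameters, so these can then be taken rational.

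Suppose $\Delta>\Delta_0$, and let $y$ be as in the proof of Theorem 3.2. Use (6) with $\rho=1$ and a small fixed $h$. The integrals of $K_h(\cdot-y)$ under the two measures are at least $ch^d$ and at most $C(h/\Delta_0)^q$, respectively. The difference of means is thus bounded below and the variances are bounded, which suffices for large $n$.

Suppose $\Delta\le\Delta_0$. Choose a power of two $h$ as in (7), and let $\lambda=\max\{h^\beta,C_1\lambda_*\}$. For large $C_3$, the last two terms of (3) ensure that Theorems 3.2 and 3.3 apply, and $h\ge1/n$. Since $\lambda_*\le\sigma$, it is enough to verify
$$\frac n{\log n}\,\Delta^\gamma\ge C(\Delta+\sigma)\,e^{\ell/2}. \tag{A.8}$$

If $\Lambda\le1$, then $\ell$ is bounded, and (A.8) follows from the first two terms of (3). If $\Lambda>1$, then $\Lambda\ge e^\ell/4$. Moreover $\lambda_*\ge\sigma/(4\ell^2)$, so $\Delta\ge cC_3(\sigma/\ell^2)^{1+s}$. Therefore
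$$\min\Big\{\frac{n\Delta^\gamma}{\sigma\log n},\ \frac{n\Delta^{\gamma-1}}{\log n}\Big\}\ge cC_3\,\Lambda\,\ell^{-C}\ge cC_3\,e^{\ell/2},$$
which gives (A.8) for large $C_3$.

Thus $\mathbb E\,d_H(\hat M,M)\le C_3\delta_n+1/n\le C\delta_n$. Lemma A.2(i) gives the same bound for the boundary. ∎

## Appendix B. Proofs for the Lower Bound

All alternatives lie in $\mathbb R^d\times\{0\}$, so the remaining coordinates carry no information and can be discarded. By Lemma A.2(i), alternatives with separated boundaries also have separated supports, so one argument covers both losses. We may assume that $n$ is large, since the risk is nonincreasing in $n$ and $\delta_n\le C$.

Write $\varphi_\sigma$ for the noise density. For finite measures, put
$$\mathcal H(\nu_0,\nu_1)=\int\big(\sqrt{\nu_0*\varphi_\sigma}-\sqrt{\nu_1*\varphi_\sigma}\big)^2 .$$
We use two standard tools: a hypercube argument that retains the logarithm, as in [18], and moment matching, as in [6, 24].

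**Lemma B.1.** *Suppose the measures $\mu_\omega=\mu_0+\sum_{j=1}^m\nu_{j,\omega_j}$, for $\omega\in\{0,1\}^m$, belong to $\mathcal P$, and their boundaries are pairwise at distance at least $\delta$. Suppose all $\nu_{j,i}$ have the same mass, at most $1/(2m)$, and*
$$4n\,\mathcal H(\nu_{j,0},\nu_{j,1})\le\log m\quad\text{for all }j.$$
*Then the minimax risk is at least $c\delta$.*

*Proof.* Write $\mu_\omega$ as the equal mixture of the probability measures $\mu_0+m\nu_{j,\omega_j}$. Reveal the mixture label of each observation, and give $\omega$ the uniform prior.

Let $\mathcal H_j=\mathcal H(\nu_{j,0},\nu_{j,1})\le1/m$. After adding noise, the two possible laws for label $j$ have Hellinger affinity at least $1-m\mathcal H_j/2\ge e^{-m\mathcal H_j}$. If this label occurs $n_j$ times, the Bayes error for $\omega_j$ is at least $\frac14e^{-2mn_j\mathcal H_j}$.

At least half of the labels have $n_j\le2n/m$, and each of these has error at least $1/(4m)$. Given the labels, the $m$ testing problems are independent. So $\omega$ is recovered with probability at most $e^{-1/8}$, whereas an estimate with error below $\delta/2$ would recover it. ∎

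**Lemma B.2.** *Suppose $\nu_0$ dominates $c$ times Lebesgue measure on a set $S$. Let $\alpha=\nu_1-\nu_0$, with total variation $|\alpha|$, and define*
$$\|\alpha\|_{z_0}^2=\int\frac{(\alpha*\varphi_\sigma)^2(y)}{\varphi_\sigma(y-z_0)}\,dy=\iint e^{\langle z-z_0,\,z'-z_0\rangle/\sigma^2}\,d\alpha(z)\,d\alpha(z').$$
*Then $\mathcal H(\nu_0,\nu_1)\le C|S|^{-1}\sup_{z_0\in S}\|\alpha\|_{z_0}^2$.*

*If a signed measure $\alpha$ is supported within distance $R$ of $z_0$, then $\|\alpha\|_{z_0}^2\le|\alpha|^2e^{R^2/\sigma^2}$. If it also annihilates polynomials of degree less than $N$, where $N\ge R^2/\sigma^2$, then*
$$\|\alpha\|_{z_0}^2\le|\alpha|^2\Big(\frac{eR^2}{\sigma^2N}\Big)^N.$$

*Proof.* Use $(\sqrt a-\sqrt b)^2\le(a-b)^2/a$, and apply Jensen's inequality to the reciprocal of the average of $\varphi_\sigma(y-z_0)$ over $z_0\in S$. This proves the first claim. For the others, expand the exponential. The vanishing moments remove its first $N$ terms, and $\sum_{j\ge N}x^j/j!\le(ex/N)^N$ for $0\le x\le N$. ∎

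*Proof of the lower bound in Theorem 3.1.* Fix a smooth convex body $M_0\subset B(0,1/10)\subset\mathbb R^d$ that coincides with $\{(u,t):t\ge0\}$ in the cube $[-2a,2a]^d$, for a small constant $a$. Let $f_0$ be its uniform density.

We place $m$ disjoint cubes of equal size in $[0,a]^{d-1}$, and modify the boundary or the density over each cube. The measure $\nu_{j,i}$ is the part of the modified measure that lies over the $j$-th cube with $t\le a$. For small $a$, these parts have total mass at most $1/2$.

If the new boundary $t=g(u)$ and the relative change of density are small in $C^\beta$ and $C^s$ respectively, the alternatives belong to $\mathcal P$ for $A\ge A_0$. Alternatives that differ over some cube have boundaries at distance at least $c\|g\|_\infty$. Below, $\epsilon$ is a small constant, and $b$ is a smooth function supported inside the unit cube with $\|b\|_\infty=1$.

Removing the noise in the $u$ directions can only increase $\mathcal H$. Hence
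$$\mathcal H(\nu_{j,0},\nu_{j,1})\le\int\mathcal H_u\,du, \tag{B.1}$$
where $\mathcal H_u$ is the corresponding quantity for the one-dimensional fibers over $u$.

*Step 1: the first two terms.* Use cubes of side $h$, and choose $b$ with $\int b=0$. Over each cube, the boundary is either flat or a translate of $g(u)=\epsilon h^\beta b(u/h)$. The density is constant.

The total variation bound gives $\mathcal H_u\le C|g(u)|$. When $|g(u)|\le\sigma$, Lemma B.2 with $S=[0,a\sigma]$ gives $\mathcal H_u\le Cg(u)^2/\sigma$. Therefore
$$\mathcal H\le Ch^{d-1}\min\{h^\beta,\ h^{2\beta}/\sigma\}.$$
Take $h$ to be a small constant times the larger of $(\log n/n)^{1/(\beta+d-1)}$ and $(\sigma\log n/n)^{1/(2\beta+d-1)}$. Then $\log m\ge c\log n$, and Lemma B.1 gives the first two terms of (3).

If $\Lambda\le1$, the last two terms of (3) are at most $\sigma^{1+s}$, which is at most the second term. We therefore assume $\Lambda>1$ from now on. Put $\varsigma=\sigma\sqrt\ell$, and note that
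$$\Lambda\le e^\ell,\qquad \log n\le C\big(\ell+\log(1/\sigma)\big). \tag{B.2}$$

*Step 2: the term $\lambda_*^{1+s}$.* For a large constant $C_4$, set
$$w=a\min\{1,\varsigma\},\quad N=\Big\lceil\frac{C_4\ell}{\log(2+\varsigma)}\Big\rceil,\quad \lambda=\frac w{N^2},\quad h=\lambda^{(1+s)/\beta},\quad \delta=\epsilon\lambda^{1+s}.$$
Then $\lambda\asymp\lambda_*/C_4^2$, $\lambda\le C\sigma/C_4^2$ and $\delta\le\lambda\le h$. We will hide a layer of thickness $\delta$ by changing the density.

Let $k=\lceil s\rceil+1$. Let $\mathsf K(t,t')$ be the reproducing kernel of the polynomials of degree less than $N$ in $L^2([0,w],(1-t/w)^k\,dt)$, and put
$$\mathsf R(t,t')=(1-t/w)^k\,\mathsf K(t,t').$$
Thus $\int_0^w\mathsf R(t,t')P(t)\,dt=P(t')$ whenever $\deg P<N$.

For polynomials of degree at most $N+k$ on an interval of length comparable to $w$, the Nikolskii and Markov inequalities [4] read
$$\|P\|_\infty^2\le C\lambda^{-1}\|P\|_2^2,\qquad \|P'\|_\infty\le C\lambda^{-1}\|P\|_\infty.$$
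By Chebyshev's extremal inequality [4], enlarging the interval by $\lambda$ increases $\|P\|_\infty$ by at most a constant factor.

Apply these facts on $[0,w/2]$, where the weight is bounded below. They give $\mathsf K(t',t')\le C/\lambda$ for $t'\in[-\lambda,w/2]$. Since $\|\mathsf R(\cdot,t')\|_2^2\le\mathsf K(t',t')$, they then give $|\mathsf R|\le C/\lambda$ on $[0,w]\times[-\lambda,w/2]$. On this rectangle, the derivatives of $\mathsf R$ of order $j\le k$ are at most $C\lambda^{-1-j}$.

Use cubes of side $h$, take $b\ge0$, and define
$$V(u,t)=\int_{-\delta b(u/h)}^0\mathsf R(t,t')\,dt'\quad\text{for }0\le t\le w,\qquad V=0\quad\text{for }t>w.$$
This function vanishes to order $k$ at $t=w$. Because $\delta\le\lambda\le h$, its derivatives of order $j\le k$ are at most $C\delta\lambda^{-1-j}$. By interpolation, $\|V\|_{C^s}\le C\epsilon$, and the same holds for any sum of its translates over different cubes. Higher-order reflection in $t$ extends these sums to $t<0$ without changing the cubes over which they are supported.

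Over each cube, we use one of two alternatives:

- the flat boundary, with density $f_0(1+V)$;
- the boundary $t=-\delta b(u/h)$, with density $f_0$.

On every fiber, the two alternatives have the same moments of degree less than $N$. In particular, the total mass does not depend on $\omega$, and we adjust $f_0$ to make it one.

The difference on a fiber is supported in $[-w,w]$ and has total variation at most $C(\delta+w\delta/\lambda)\le C\delta N^2$. Apply Lemma B.2 with $S=[0,a\sigma]$ and $R=2w$. For large $C_4$,
$$\frac{eR^2}{\sigma^2N}\le\frac C{C_4}\min\{1,\varsigma^{-2}\}\log(2+\varsigma)\le\frac1{2+\varsigma}.$$
By (B.1) and (B.2),
$$n\mathcal H\le Cn\,h^{d-1}\delta^2N^4\sigma^{-1}e^{-C_4\ell}\le C\Lambda(\log n)N^4e^{-C_4\ell}\le CC_4^4\,e^{-(C_4-6)\ell}\log(e/\sigma).$$
On the other hand, $h\le\lambda^{1/\beta}$, so $\log m\ge c\log(e/\sigma)$ for large $C_4$. Lemma B.1 applies once $C_4$ is large enough, and it gives the lower bound $c\lambda_*^{1+s}$.

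*Step 3: the term $h_*^\beta$ when $\ell<\epsilon_1\log(1/\sigma)$.* The small constant $\epsilon_1$ is fixed below. In this range $h_*\asymp\sigma/\sqrt\ell$. If $s<\beta-1$, then $h_*^\beta\le C\lambda_*^{1+s}$, and Step 2 suffices. So let $s=\beta-1$, in which case $\Lambda=n\sigma^{2\beta+d-2}/\log n$.

Choose a small constant $c_1$, then a large constant $C_5$, and put
$$N=2\lceil C_5\ell\rceil,\qquad h=c_1\sigma/\sqrt N,\qquad \epsilon_1=1/(4C_5).$$
Then $\sigma\le e^{-N}$. Use cubes of side $(N+1)h$ and constant density. Over each cube, the boundary is either flat or a translate of
$$g(u)=\epsilon h^\beta\binom N{N/2}^{-1}\sum_{j=0}^N(-1)^j\binom Nj\,b(u/h-je_1).$$
This is a finite difference of order $N$, so it is orthogonal to all polynomials of degree less than $N$. Also
$$\|g\|_{C^\beta}\le C\epsilon,\qquad \|g\|_\infty=\epsilon h^\beta\le\sigma^2,\qquad \|g\|_1\le C\sigma^{\beta+d-1}.$$

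Apply Lemma B.2 in $\mathbb R^d$, with $S$ the product of the cube and $[0,a\sigma]$. Then $|S|\ge c\sigma^d$, and our choice of constants allows $R^2=\sigma^2N/e^2$. Up to the factor $-f_0$, the difference of the two measures is
$$\int g(u)\,\delta_{(u,0)}\,du+\int\!\!\int_0^{g(u)}\big(\delta_{(u,t)}-\delta_{(u,0)}\big)\,dt\,du,$$
where $\delta_z$ denotes a point mass.

By Lemma B.2, the first part has norm at most $\|g\|_1e^{-N/2}$. Differentiating the exponential kernel in that lemma gives
$$\|\delta_{(u,t)}-\delta_{(u,0)}\|_{z_0}\le|t|\,\sigma^{-1}e^{R^2/\sigma^2}.$$
So the second part has norm at most $\|g\|_1\sigma e^{N/2}\le\|g\|_1e^{-N/2}$. It follows that
$$n\mathcal H\le Cn\sigma^{2\beta+d-2}e^{-N}\le Ce^{-(2C_5-1)\ell}\log(1/\sigma).$$
The cubes have side at most $\sigma\sqrt{\log(1/\sigma)}$, so $\log m\ge c\log(1/\sigma)$. For large $C_5$, Lemma B.1 gives the lower bound $ch^\beta\ge ch_*^\beta$.

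*Step 4: the term $h_*^\beta$ when $\ell\ge\epsilon_1\log(1/\sigma)$.* Now (B.2) gives $\log n\le C\ell$. We use two boundaries that oscillate in opposite phase, as in [5, 13], and place them on a sphere to exploit its symmetry.

Let $L=\lceil C_6/h_*\rceil$. For a unit vector $v\in\mathbb R^d$, let $\theta(v)$ be the polar angle of $(v_1,v_2)$. Let $\kappa$ be a smooth function on $[0,1]$ that vanishes near $0$ and has $\kappa(1)=1$. Take $\mu$ uniform on the star-shaped body with radial function
$$\tfrac1{10}\Big(1+\epsilon L^{-\beta}\,\kappa(v_1^2+v_2^2)\cos L\theta(v)\Big).$$
Let $O_\theta$ be the rotation by $\theta$ in the first two coordinates. The measure $\mu$ and its rotation by $\pi/L$ both belong to $\mathcal P$, and their boundaries are at distance at least $cL^{-\beta}$.

Consider the $L^1$-valued entire function
$$\Psi(\theta)=\int\varphi_\sigma(\cdot-O_\theta z)\,d\mu(z),$$
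which has period $2\pi/L$. For complex $\zeta$, we have $\|\varphi_\sigma(\cdot-\zeta)\|_1=e^{|\operatorname{Im}\zeta|^2/(2\sigma^2)}$. Put $\vartheta=\log(1+\varsigma)$. For real $\theta$,
$$|\operatorname{Im}O_{\theta\pm i\vartheta}z|\le\sinh\vartheta\le\varsigma,\qquad\text{so}\qquad \|\Psi(\theta\pm i\vartheta)\|_1\le e^{\ell/2}.$$
Shifting the contour shows that the Fourier coefficient of $\Psi$ at frequency $jL$ has norm at most $e^{\ell/2-|j|L\vartheta}$. Since $L\vartheta\ge C_6\ell$, for large $C_6$ we obtain
$$\|\Psi(0)-\Psi(\pi/L)\|_1\le2\sum_{j\ne0}e^{\ell/2-|j|C_6\ell}\le\frac1n.$$
The two laws of the full sample are therefore at total variation distance at most $1/2$. Le Cam's two-point bound gives risk at least $cL^{-\beta}\ge ch_*^\beta$.

The risk is thus bounded below by a constant times each of the four terms of (3), and hence by a constant times their sum. ∎
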